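\documentclass{amsart}

\usepackage{a4wide}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\S}{{\mathbb{S}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\g}{{\mathfrak{g}}}
\newcommand{\h}{{\mathfrak{h}}}
\newcommand{\fa}{{\mathfrak{a}}}
\newcommand{\cG}{{\mathcal{G}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\abs}[1]{{\lvert #1\rvert}}
\newcommand{\wt}{\widetilde}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{gromov}{Theorem (Gromov)}

\theoremstyle{definition}
\newtheorem*{defi}{Definition}

\numberwithin{equation}{section}

\begin{document}

\title[Desingularisation of arbitrary symplectic quotients]{Desingularisation
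  of symplectic orbifolds and of symplectic quotients at arbitrary
  coadjoint orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We prove that every symplectic orbifold, and more generally every
  symplectic quotient by a compact Lie group, can be resolved by a
  smooth symplectic manifold, with the symplectic form unchanged
  outside any prescribed neighbourhood of the singular set. The
  coadjoint orbit is arbitrary, the moment map need not be transverse
  to it, and nothing is assumed to be compact.

  When the singular set is compact, the resolution can be made
  equivariant, and its exceptional set is a union of symplectic
  submanifolds of codimension two that meet orthogonally.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that a compact Lie group $G$ acts on a symplectic manifold
$(W,\omega)$ with an equivariant moment map $\mu:\,W\to\g^*$. Our sign
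convention is $i_{\xi_W}\omega=-d\mu^\xi$ for $\xi\in\g$. The
reduction $\mu^{-1}(\cO)/G$ at a coadjoint orbit $\cO$ is also the
reduction of $W\times\cO^-$ at zero, so every symplectic quotient can
be written as
\begin{equation*}
  M=Z/G\;,\qquad Z=\mu^{-1}(0)\;.
\end{equation*}
Call $x\in Z$ \textbf{regular} if all points of $Z$ near $x$ have
stabiliser conjugate to that of $x$. By \cite{SL}, the regular orbits
form a dense open subset of $M$, which is a manifold with an induced
symplectic form $\omega_M$. Its complement $X$ is the \textbf{singular
set}.

Niederkrüger and Pasquotto \cite{NP2}, extending \cite{NP1}, resolved
those symplectic orbifolds that are quotients of a presymplectic
manifold by a torus and have compact singular set. Their theorem
applies to $\mu^{-1}(\cO)/G$ under three hypotheses: $\mu$ is
transverse to $\cO$, the stabilisers of the points of $\cO$ are tori,
and $X$ is compact. We remove all three. Resolutions are defined in
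Section~\ref{sec:resolutions}.

\begin{theorem}\label{main}
  Let $M$ be the reduction of a Hamiltonian $G$--manifold at any
  coadjoint orbit, where $G$ is a compact Lie group, and let $U$ be
  any neighbourhood of the singular set $X$. Then $M$ has a symplectic
  resolution $p:\,(\wt M,\wt\omega)\to M$ supported on $U$. The set
  $p^{-1}(X)$ is a locally finite union of closed submanifolds $D_i$
  of codimension two with normal crossings.
\end{theorem}

\begin{theorem}\label{compact}
  If $X$ is compact, the resolution can be chosen with both of the
  following properties.
  \begin{itemize}
  \item[(a)] The $D_i$ are compact, symplectic and finite in number.
    Where they meet, their symplectic normal planes are pairwise
    $\wt\omega$--orthogonal.
  \item[(b)] Given an action of a compact Lie group $K$ on $W$ that
    commutes with $G$ and preserves $\omega$ and $\mu$, the group $K$
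    acts symplectically on $\wt M$ and $p$ is equivariant. If the
    $K$--action on $W$ has a $G$--invariant moment map, then the one
    on $\wt M$ has a moment map that agrees with it over $M-U$.
  \end{itemize}
\end{theorem}

Every symplectic orbifold is a symplectic quotient by a unitary group,
and so we obtain the following.

\begin{corollary}\label{orbifolds}
  Every symplectic orbifold has a symplectic resolution supported on
  any given neighbourhood of its set of orbifold singularities. If
  this set is compact, then the resolution can be chosen to satisfy
  \textup{(a)}, and to be equivariant for a given symplectic or
  Hamiltonian action of a compact Lie group as in \textup{(b)}.
\end{corollary}

A symplectic cut \cite{Le} is a reduction of $W\times\C$ whose
singular set lies in the cut locus. Thus Theorem~\ref{compact} also
resolves, equivariantly, the cut at any compact level of the
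Hamiltonian. Regular levels were treated in \cite{NP2}.

The problem of symplectic desingularisation goes back to Gromov
\cite{Gr}. Apart from torus quotients, it has been solved for isolated
orbifold singularities \cite{MW,CFM}, for orbifolds with homogeneous
isotropy \cite{MR}, and for orbifolds of dimension four \cite{Ch,MMR},
under compactness assumptions. To our knowledge it was open for
general compact orbifolds from dimension six on. For singular
quotients, Kirwan's partial desingularisation \cite{Ki2}, in the
symplectic form studied by Meinrenken and Sjamaar \cite{MS}, produces
an orbifold. Abouzaid and Bai \cite{AB} resolve stably complex
orbifolds by stably complex manifolds, with a view to bordism.

Our proof draws on three sources. We first turn $M$ into a torus
quotient, by combining Kirwan's blow-ups with the
``divisorialification'' of algebraic stacks due to Bergh \cite{Be} and
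Bergh and Rydh \cite{BR}, which is also used in \cite{AB}. The
function $m$ of Section~\ref{sec:stratum} is modelled on their
divisorial index. The torus quotient is then resolved by the surgery
of \cite{NP1,NP2}, which we rework in order to follow the exceptional
set and to allow unbounded isotropy. If $X$ is not compact, the size
of the surgeries has to vary from point to point, and the resulting
$2$--form need not be closed. We correct this with Gromov's
$h$--principle. This last step does not preserve (a) or (b), and we do
not claim them for non-compact $X$.

\section{Almost Hamiltonian manifolds and their quotients}

The components of a manifold may have different, but bounded,
dimensions. A closed submanifold is one that is closed as a subset.
Orbifolds are effective. We write $G_x$ for the stabiliser of $x$,
$\g_x$ for its Lie algebra, and $\g x$ for the tangent space of the
orbit.

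\begin{defi}
  An \textbf{almost Hamiltonian $G$--manifold} is a $G$--manifold $W$
  with an invariant non-degenerate $2$--form $\omega$, not necessarily
  closed, and an equivariant map $\mu:\,W\to\g^*$ such that
  $i_{\xi_W}\omega=-d\mu^\xi$. Its \textbf{reduced space} is $M=Z/G$,
  where $Z=\mu^{-1}(0)$. A function on $M$ is \textbf{smooth} if it is
  induced by an invariant smooth function on $W$.
\end{defi}

Throughout, $W$ also carries an action of a compact Lie group $K$,
possibly trivial, that commutes with $G$ and preserves $\omega$ and
$\mu$. Moment maps for $K$ are understood to be $G$--invariant. The
next notion records the exceptional sets created so far.

\begin{defi}
  A \textbf{marking} of $W$ is a locally finite family of closed
  $G\times K$--invariant submanifolds $D_i$ of codimension two, each
  with the germ along $D_i$ of an involution $\sigma_i$, such that:
  \begin{itemize}
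  \item[(i)] $\sigma_i$ has fixed set $D_i$, commutes with
    $G\times K$, and preserves $\omega$ and $\mu$;
  \item[(ii)] at points of $D_i\cap D_j$, $i\ne j$, the germs
    $\sigma_i$ and $\sigma_j$ commute, and the $(-1)$--eigenspaces of
    their differentials, called the \textbf{normal planes}, are
    distinct;
  \item[(iii)] $D_i\cap Z$ is nowhere dense in $Z$.
  \end{itemize}
  The \textbf{marked set} of $M$ is $(Z\cap\bigcup D_i)/G$.
\end{defi}

Joint eigenspaces of commuting linear symplectic involutions are
symplectic and mutually orthogonal. Hence $\omega$ is non-degenerate
on each $D_i$, the normal planes at a point are pairwise
$\omega$--orthogonal, and the $D_i$ have normal crossings.

An object on $W$ will be called \textbf{symmetric} if it is invariant
under $G\times K$, and under each $\sigma_i$ near $D_i$. Every
$G\times K$--orbit has arbitrarily small neighbourhoods that meet only
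those $D_i$ which contain the orbit, and on which the compact group
generated by $G\times K$ and the corresponding $\sigma_i$ acts.
Averaging over these groups gives symmetric partitions of unity, and
then symmetric cut-off functions, metrics and connections. Polar
decomposition gives symmetric compatible complex structures.

We shall often use that an invariant $1$--form $\lambda$ satisfies
\begin{equation}\label{cartan}
  i_{\xi_W}d\lambda=-d\bigl(\lambda(\xi_W)\bigr)\;.
\end{equation}
The following two versions of minimal coupling are standard.

\begin{lemma}\label{coupling}
  \textup{(i)} Let $G$ act locally freely on $P$, with connection form
  $\vartheta$, and let $\omega_P$ be an invariant $2$--form whose
  kernel at each $x$ is $\g x$. Then
  $\omega_P+d\langle\eta,\vartheta\rangle$ makes a neighbourhood of
  $\{\eta=0\}$ in $P\times\g^*$ an almost Hamiltonian $G$--manifold
  with zero level $P$.

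  \textup{(ii)} Let $Q$ be an equivariant principal circle bundle over
  an almost Hamiltonian $G$--manifold $W$, with invariant connection
  form $\vartheta$. Then $\omega+d(\eta\,\vartheta)$ makes a
  neighbourhood of $\{\eta=0\}$ in $Q\times\R$ an almost Hamiltonian
  $G\times\S^1$--manifold with zero level $Q|_Z$.
\end{lemma}

\begin{proof}
  Along $\{\eta=0\}$ the added term pairs the $\eta$--directions
  perfectly with the orbit directions of $P$, respectively the fibre
  direction of $Q$. So the form is non-degenerate there. By
  \eqref{cartan}, the moment map is $\eta$ in (i). In (ii) it has
  components $\mu^\xi+\eta\,\vartheta(\xi_Q)$ and $\eta$.
\end{proof}

Both constructions preserve closedness. If $K$ and the involutions of
a marking act on $P$ or $Q$, we take $\vartheta$ symmetric and let
them act trivially on $\eta$. A moment map for $K$ then extends, again
by \eqref{cartan}.

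\subsection{Resolutions and modifications}\label{sec:resolutions}

\begin{defi}
  A \textbf{blow-down} is a proper continuous surjection with
  connected fibres that pulls back smooth functions to smooth
  functions. A \textbf{symplectic resolution} of a symplectic quotient
  $M$, \textbf{supported on} $U$, is a symplectic manifold
  $(\wt M,\wt\omega)$ with a blow-down $p:\,\wt M\to M$ such that $p$
  is a diffeomorphism over $M-X$, and $\wt\omega=p^*\omega_M$ over the
  complement of a closed subset of $M$ contained in $U$. If
  $\wt\omega$ is only required to be non-degenerate, we speak of an
  \textbf{almost symplectic resolution}.
\end{defi}

This asks slightly more than \cite{NP2}, where a continuous surjection
takes the place of the blow-down.

\begin{proof}[Proof of Corollary~\ref{orbifolds}, assuming the theorems]
  Choose a $K$--invariant compatible almost complex structure on the
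  orbifold $M^{2n}$. The unitary frame bundle $P$ is a manifold with
  commuting actions of $\mathrm{U}(n)$ and $K$. We have
  $P/\mathrm{U}(n)=M$, and the $\mathrm{U}(n)$--stabilisers are the
  local groups of $M$. Lemma~\ref{coupling}(i), applied to the
  pull-back of the symplectic form, presents $M$ as a symplectic
  quotient. Points with trivial local group are dense, so they are
  exactly the regular ones.
\end{proof}

The individual steps of the construction will be of the following
kind.

\begin{defi}
  Let $W$ be a marked almost Hamiltonian $G$--manifold with marked set
  $\Delta\subset M$, and let $U$ be a neighbourhood of a closed set
  $\Xi\subset M$. A \textbf{modification along $\Xi$, supported on
  $U$,} is a marked almost Hamiltonian $G\times\T^l$--manifold $W'$,
  for some $l\ge0$, with a $K$--equivariant blow-down $b:\,M'\to M$
  such that:
  \begin{itemize}
  \item[(M1)] over $M-\Xi$, the map $b$ is induced by an equivariant
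    diffeomorphism from $Z'$ to $Z\times\T^l$, meaning a homeomorphism
    which, like its inverse, has local smooth extensions;
  \item[(M2)] over the complement of a closed subset of $M$ contained
    in $U$, this diffeomorphism matches the restrictions of $\omega'$
    and $\omega$;
  \item[(M3)] the marked set of $M'$ is $b^{-1}(\Delta\cup\Xi)$;
  \item[(M4)] if $\omega$ is closed and $\Xi$ is compact, then
    $\omega'$ is closed, and a moment map for $K$ on $W$ yields one on
    $W'$ that agrees with it over $M-U$.
  \end{itemize}
\end{defi}

A modification along $\Xi$, followed by one along $\Xi'\subset M'$
supported on $b^{-1}(U)$, is a modification along $\Xi\cup b(\Xi')$
supported on $U$.

\section{Construction of the resolution}\label{sec:construction}

\subsection{Strategy}

The aim of this section is the following statement, which contains
Theorem~\ref{compact}.

\begin{proposition}\label{almost}
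  In the situation of Theorem~\ref{main} there is an almost symplectic
  resolution supported on $U$ for which $p^{-1}(X)$ is as described
  there. If $X$ is compact, it can be chosen to be symplectic and to
  satisfy \textup{(a)} and \textup{(b)}.
\end{proposition}

We deal with one factor of the group at a time. Let $W$ be a marked
almost Hamiltonian $G$--manifold, where $G=A\times\T$ is the product
of a compact Lie group and a torus, and assume that
\begin{equation}\label{star}
  \g_x\subset\fa\quad\text{for all }x\in Z\;.
\end{equation}
Call $x\in Z$ \textbf{$A$--singular} if there are points $y\in Z$
arbitrarily close to $x$ for which $A_y$ is not conjugate to $A_x$.
These points form a closed set. Denote its image in $M$ by $X_A$.

\begin{lemma}\label{abelian}
  There is a modification along $X_A$, supported on any given
  neighbourhood of $X_A$, that satisfies \eqref{star} and has no
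  $A$--singular points.
\end{lemma}

\begin{lemma}\label{circle}
  If $A=\S^1$ and $G$ acts locally freely on $Z$, such a modification
  exists with $l=0$.
\end{lemma}

\begin{lemma}\label{divide}
  If there are no $A$--singular points, then $P=Z/A$ is a manifold on
  which $\T$ acts locally freely. It is the zero level of a marked
  almost Hamiltonian $\T$--manifold that induces the same form on $P$,
  and the same smooth functions and marked set on $M$, as $W$ does.
  Closedness of the form and moment maps for $K$ are inherited.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{almost}]
  Start with $A=G$, the trivial torus and the empty marking, so that
  $X_A=X$. Lemmas~\ref{abelian} and~\ref{divide} replace $G$ by a
  torus $\T^r$ that acts locally freely on the zero level. By (M1) the
  action is free over $M-X$, and by (M3) the marked set is the
  preimage of $X$.

  Write $\T^r=\S^1\times\T^{r-1}$ and apply Lemmas~\ref{circle}
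  and~\ref{divide} with $A=\S^1$. All $A$--singular points lie over
  $X$, so we arrive at the same situation with $r-1$ in place of $r$.
  After $r$ such steps the group is trivial, and the reduced space is
  a marked manifold $\wt M$ with a non-degenerate $2$--form. If all
  supports are chosen over $U$, the composite blow-down $p$ is a
  $K$--equivariant almost symplectic resolution supported on $U$, and
  the marked set is $p^{-1}(X)$.

  If $X$ is compact, then by properness every modification is along a
  compact set. So (M4) gives $d\wt\omega=0$ and (b), and the marking
  gives (a).
\end{proof}

It remains to prove the three lemmas. Lemmas~\ref{abelian}
and~\ref{circle} come from the same surgery, a cut around the
$A$--singular stratum of least dimension, performed with two different
circle actions.

\subsection{The minimal stratum and its neighbourhood}\label{sec:stratum}

Call a closed symmetric submanifold $C\subset Z$ \textbf{admissible}
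if the spaces $\g x$, $x\in C$, form a subbundle $\cG$ of $TC$ which
is the kernel of $\omega_C:=\omega|_{TC}$. Then $N=TC^\omega/\cG$ is a
symplectic vector bundle, with fibrewise form $\omega_N$. Choose a
symmetric projection $\vartheta:\,TC\to\cG$, and a symmetric
compatible complex structure and unitary connection $\nabla$ on $N$.
On the total space of
\begin{equation*}
  \pi:\,Y=\cG^*\oplus N\to C\;,
\end{equation*}
whose points we write as $(x,\eta,v)$, put
\begin{equation*}
  \lambda=\langle\eta,\vartheta\circ d\pi\rangle
  +\tfrac12\,\omega_N(v,\nabla v)\;,\qquad
  \omega_Y=\pi^*\omega_C+d\lambda\;,\qquad
  \mu_Y^\xi=\lambda(\xi_Y)\;.
\end{equation*}
By \eqref{cartan}, $i_{\xi_Y}\omega_Y=-d\mu_Y^\xi$. The involution
$\sigma_i$ acts linearly on $Y$ over a neighbourhood of $C\cap D_i$.

\begin{proposition}\label{neighbourhood}
  After a symmetric change of $\omega$ in an arbitrarily small
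  neighbourhood of $C$, which affects neither $\mu$ nor the values of
  $\omega$ at points of $C$, there is a symmetric diffeomorphism
  between neighbourhoods of $C$ in $Y$ and in $W$ that extends the
  identity of $C$ and identifies $(\omega_Y,\mu_Y)$ with
  $(\omega,\mu)$. It identifies $D_i$ with the fixed set of the linear
  involution $\sigma_i$. If $\omega$ is closed, no change is needed.
\end{proposition}

For closed forms and without marking this is a case of the constant
rank embedding theorem (see \cite{SL}). The general case is proved in
the appendix.

Identify $\cG_x^*$ with the annihilator of $\g_x$ in $\g^*$. Then
$\mu_Y(x,\eta,v)=\eta+q_x(v)$, where $q_x:\,N_x\to\g^*$ is quadratic
and $q_x^\xi(v)=\frac12\omega_N(v,\xi v)$ for $\xi\in\g_x$. The zero
level of $\mu_Y$ is therefore
\begin{equation}\label{cone}
  Z_Y=\bigl\{(x,-q_x(v),v)\bigm|\, v\in\Lambda_x\bigr\}\;,\qquad
  \Lambda_x=\bigl\{v\in N_x\bigm|\,\omega_N(v,\xi v)=0
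  \text{ for all }\xi\in\g_x\bigr\}\;.
\end{equation}
The scalings $\delta_t(x,\eta,v)=(x,t^2\eta,tv)$ are symmetric and
satisfy $\delta_t^*\lambda=t^2\lambda$. In particular they preserve
$Z_Y$ and the $D_i$.

We now use \eqref{star}. The \textbf{stratum} of $x\in Z$ is the set
of all $y\in Z$ with $A_y$ conjugate to $A_x$.

\begin{proposition}\label{strata}
  Near $x$ the stratum of $x$ is a submanifold of $W$, and the kernel
  of $\omega$ on its tangent space at $x$ is $\g x$. Let $m(x)$ be its
  dimension at $x$ minus $\dim\g x$. If there are $A$--singular
  points, let $m_0$ be the least value of $m$ on them. Then
  \begin{equation*}
    C=\bigl\{x\in Z\bigm|\, x\text{ is $A$--singular and }m(x)=m_0\bigr\}
  \end{equation*}
  is admissible, and for $x\in C$ we have $N_x^{A_x}=0$ and
  $\Lambda_x\neq\{0\}$.
\end{proposition}

\begin{proof}
  If we forget $K$ and the marking, the orbit $Gx$ is admissible. Let
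  $H=G_x$ and $V=(\g x)^\omega/\g x$. By
  Proposition~\ref{neighbourhood} and \eqref{cone}, an equivariant
  embedding of a neighbourhood of the zero section of $G\times_HV$
  identifies $G\times_H\Lambda$ with $Z$ near $Gx$. Here
  $\Lambda\subset V$ is the zero level of the quadratic moment map of
  $H$.

  The group $A_x=A\cap H$ is normal in $H$, and has Lie algebra $\h$
  by \eqref{star}. So $V=V^{A_x}\oplus V'$ as symplectic
  representations of $H$, and $\Lambda=V^{A_x}\times\Lambda'$ with
  $\Lambda'=\Lambda\cap V'$. For $u\in V^{A_x}$ and $v\in\Lambda'$,
  the stabiliser in $A$ of $y=[1,u+v]$ is $(A_x)_v$. If $v\ne0$, this
  is a proper closed subgroup of $A_x$, and hence not conjugate to it.
  Thus the stratum of $x$ is locally $G\times_HV^{A_x}$. Its tangent
  space at $x$ is $\g x\oplus V^{A_x}$, on which $\omega$ has kernel
  $\g x$. All its orbits have dimension $\dim G-\dim A_x$. Its points
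  near $x$ are all $A$--singular if $\Lambda'\ne\{0\}$, and none of
  them is otherwise.

  Suppose that $v\ne0$. The stratum of $y$ contains the nearby points
  $[1,u'+tv]$ with $u'\in V^{A_x}$ and $t>0$, so its tangent space
  contains $V^{A_x}\oplus\R v$. This space meets $\g y$ trivially,
  because $\g y\cap V=\h v$ lies in $V'$ and is perpendicular to $v$
  for an invariant inner product. Therefore $m(y)>m(x)$.

  It follows that a limit $x$ of points of $C$, which is
  $A$--singular, has $m(x)\le m_0$ and so belongs to $C$. It also
  follows that near any $x\in C$ the set $C$ agrees with the stratum
  of $x$. Hence $C$ is a closed submanifold, with $N_x=V'$ and
  $\Lambda_x=\Lambda'$. It is symmetric because it is defined in terms
  of the $G$--action on $Z$ alone.
\end{proof}

We call $C$ the \textbf{minimal stratum}.

\begin{proof}[Proof of Lemma~\ref{divide}]
  By Proposition~\ref{strata}, $Z$ is a submanifold, and the kernel of
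  $\omega|_{TZ}$ is tangent to the $G$--orbits. The $A$--orbit type is
  locally constant, so $P$ is a manifold and $Z\to P$ is a submersion.
  By \eqref{star}, $\T$ acts locally freely on $P$. The form
  $\omega|_{TZ}$ descends to a form $\omega_P$ whose kernel is tangent
  to the $\T$--orbits.

  At $x\in D_i\cap Z$, the $(-1)$--eigenspace of $\sigma_i$ in $T_xZ$
  is non-zero, since $D_i\cap Z$ is nowhere dense in $Z$. It is
  symplectic, since $\sigma_i$ fixes $\g x$. So it is the whole normal
  plane. The involutions induced on $P$ thus have fixed sets of
  codimension two, with pairwise orthogonal symplectic normal planes.
  A moment map for $K$ descends to $P$ as well. Now apply
  Lemma~\ref{coupling}(i).
\end{proof}

\subsection{Surgery of variable size along the minimal stratum}

Let $C$ be the minimal stratum. Suppose that $\tau$ is a circle action
on $Y$, with generator $\partial_\tau$, by bundle automorphisms that
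respect the splitting $\cG^*\oplus N$, and such that:
\begin{itemize}
\item[(i)] $\tau$ preserves $\lambda$ and each $G$--orbit in $C$, and
  commutes with $G\times K$ and the $\sigma_i$;
\item[(ii)] $\tau$ is free on $\{v\ne0\}$;
\item[(iii)] the function $\rho=\lambda(\partial_\tau)$ is positive on
  $Z_Y-C$.
\end{itemize}
Both $\omega_C$ and $d\omega_C$ are annihilated by $\cG$. Hence $\tau$
preserves $\omega_Y$, and $i_{\partial_\tau}\omega_Y=-d\rho$. It also
preserves $\mu_Y$, and $\rho\circ\delta_t=t^2\rho$. Along $Z_Y$ the
form $\lambda$ vanishes on the $G$--orbits, so (iii) implies
\begin{equation}\label{transverse}
  \partial_\tau(y)\notin\g y\quad\text{for all }y\in Z_Y-C\;.
\end{equation}

\begin{proposition}\label{surgery}
  Cutting with $\tau$, as described below, gives a modification
  $\wt W$ of $W$ along $C/G$ with $l=0$. It differs from $W$ only in a
  prescribed neighbourhood of $C$.
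\end{proposition}

\begin{proof}
  \emph{The size.} Let $F=d\pi^{-1}(\cG)\subset TY$. This subbundle
  contains $\partial_\tau$ and all $\xi_Y$. Along $C$ it equals
  $\cG\oplus\cG^*\oplus N$, on which $\omega_Y$ is non-degenerate.
  Apply Proposition~\ref{neighbourhood}, and choose a closed disc
  bundle $Y_1\subset Y$, of variable radius and invariant under
  $G\times K$ and $\tau$. We take it so small that it is identified
  with a closed subset of $W$ inside the prescribed neighbourhood, and
  that $TY=F\oplus F^\omega$ on it.

  By (iii) and homogeneity there is a symmetric function
  $\epsilon:\,C\to(0,\infty)$ such that
  $Z_Y\cap\{\rho\le3\epsilon\}$ lies in the interior of $Y_1$. Here we
  write $\epsilon$ also for $\epsilon\circ\pi$, which is
  $\tau$--invariant. If $C$ is compact we take $\epsilon$ constant.
  Set
  \begin{equation*}
    f=\rho-\epsilon\;,\qquad \Sigma=Z_Y\cap\{f=0\}\;.
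  \end{equation*}

  \emph{Making $f$ a Hamiltonian for $\tau$.} Let $y\in Z_Y-C$. By
  \eqref{transverse}, the projection $\g\oplus\R\to\R$ vanishes on the
  Lie algebra of the stabiliser of $y$ in $G\times\S^1$. It therefore
  defines an invariant $1$--form on the $G\times\S^1$--orbit of $y$,
  which we pull back to an invariant tubular neighbourhood. Patching
  and averaging these forms gives a symmetric $\tau$--invariant
  $1$--form $\theta$ near $Z_Y-C$ with
  \begin{equation*}
    \theta(\partial_\tau)=1\;,\qquad
    \theta(\xi_Y)=0\quad\text{for all }\xi\in\g\;.
  \end{equation*}
  Composing with the projection onto $F$, we arrange that $\theta$
  also vanishes on $F^\omega$ at points of $Y_1$.

  Choose a neighbourhood $O$ of
  $Z_Y\cap\{\epsilon\le\rho\le3\epsilon\}$, open in $W$, contained in
  $Y_1$ and invariant under $G\times K$ and $\tau$, on which $\theta$
  is defined and $v\neq0$. Let $W_1$ be the complement in $W$ of the
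  closed set $\{y\in Y_1-O\mid\rho\le3\epsilon\}$. Take a smooth
  function $\chi$ on $\R$ equal to $1$ on $(-\infty,2]$ and to $0$ on
  $[3,\infty)$. The form
  \begin{equation*}
    \omega_1=\omega+\chi(\rho/\epsilon)\,\theta\wedge d\epsilon
  \end{equation*}
  on $O$ extends smoothly by $\omega$ to $W_1$.

  The added term has bidegree $(1,1)$ with respect to
  $F\oplus F^\omega$, since $\theta$ vanishes on $F^\omega$ and
  $d\epsilon$ vanishes on $F$. Its square is zero. Every component of
  a power of $\omega$ has even degree in both summands, and both
  summands have even rank. Hence $\omega_1$ and $\omega$ have the same
  top exterior power, and $\omega_1$ is non-degenerate. The added term
  is annihilated by all $\xi_Y$, so $\mu$ is still a moment map. On
  $O\cap\{f<\epsilon\}$ we have
  \begin{equation*}
    i_{\partial_\tau}\omega_1=-d\rho+d\epsilon=-df\;.
  \end{equation*}

  \emph{The cut.} We now follow Lerman \cite{Le}. Put
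  \begin{equation*}
    W_+=W_1-\{y\in O\mid f(y)\le0\}\;,\qquad
    Q_0=\bigl\{(y,w)\in O\times\C\bigm|\,
    f(y)=\tfrac12\abs{w}^2<\epsilon\bigr\}\;.
  \end{equation*}
  Then $Q_0$ is a level set of the Hamiltonian $f-\frac12\abs{w}^2$ of
  the free circle action $t\cdot(y,w)=(\tau_ty,t^{-1}w)$. So the
  restriction of $\omega_1+\frac i2\,dw\wedge d\bar w$ to $Q_0$ is
  invariant, and its kernel is tangent to the circle orbits. This is
  linear algebra and does not require closedness. Glue $W_+\times\S^1$
  to $Q_0$ over $\{0<f<\epsilon\}$ by
  \begin{equation*}
    (y,t)\mapsto\bigl(\tau_ty,\;t^{-1}\sqrt{2f(y)}\bigr)\;,
  \end{equation*}
  and call the result $Q$. It is a principal circle bundle over a
  manifold
  \begin{equation*}
    \wt W=W_+\sqcup E\;,\qquad E=\{w=0\}/\S^1\;.
  \end{equation*}
  The reduced form on $Q_0/\S^1$ and the form $\omega_1$ on $W_+$
  agree on the overlap, because $\sqrt{2f}$ is real. The group
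  $G\times K$ acts through the variable $y$, and the $\tau$--invariant
  map $\mu$ descends. Thus $\wt W$ is an almost Hamiltonian
  $G$--manifold. Its zero level $\wt Z$ arises from $Z$ by removing
  $Z_Y\cap\{f<0\}$ and collapsing the $\tau$--orbits in $\Sigma$.

  If $\omega$ is closed and $C$ is compact, then $\omega_1=\omega$ and
  the new form is closed. A moment map $\mu_K$ for $K$ descends,
  because $d\mu_K^\zeta(\partial_\tau)=-d\rho(\zeta_Y)=0$ for
  $\zeta\in\mathfrak{k}$. This gives (M4).

  \emph{The marking.} Let $\sigma_i$ act on $Q$ through the variable
  $y$, and add the involution $(y,w)\mapsto(y,-w)$ along $\{w=0\}$.
  These germs commute with each other and with the circle action. The
  old normal planes lie in $\ker df$, hence are tangent to $Q_0$, and
  the new one is $0\oplus\C$. They remain distinct in $\wt W$, since
  the circle direction is fixed by the involutions. The scalings show
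  that $E\cap\wt Z$ is nowhere dense in $\wt Z$. We obtain a marking
  of $\wt W$, consisting of $E$ and the images $\wt D_i$ of
  $\{y\in D_i\}\subset Q$, whose involutions lift to $Q$.

  \emph{The blow-down.} Choose a smooth non-decreasing function
  $h:\,[1,\infty)\to[0,1]$ that vanishes to infinite order at $1$, is
  positive on $(1,\infty)$, and equals $1$ on $[2,\infty)$. Define
  \begin{equation*}
    \beta(y)=\delta_{h(\rho/\epsilon)}(y)\quad\text{for }
    y\in O\cap\{f\ge0\}\;,
  \end{equation*}
  and $\beta(y)=y$ on the rest of $W_+$. As $s\mapsto s\,h(s)^2$ is a
  diffeomorphism from $(1,\infty)$ to $(0,\infty)$, the map $\beta$ is
  an equivariant open embedding of $W_+$ that takes $\wt Z-E$ onto
  $Z-C$. On $\{f=0\}$ it equals $\pi$, which sends $\tau$--orbits into
  $G$--orbits. So $\beta$ induces a continuous map
  $b:\,\wt Z/G\to M$ satisfying (M1) and (M2). Condition (M3) holds
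  because the scalings preserve the $D_i$.

  The map $b$ is proper, since $Z_Y\cap\{\rho\le3\epsilon\}$ is proper
  over $C$ and closed in $Z$. Its fibre over the orbit of $x\in C$ is
  a continuous image of the set of unit vectors in $\Lambda_x$, which
  is non-empty by Proposition~\ref{strata}. This set is a circle
  bundle over the zero level of the moment map for the identity
  component of $G_x$ acting on the projective space of $N_x$. By
  \cite{Ki1}, the zero level for a compact connected group acting on a
  compact connected symplectic manifold is connected. So $b$ is
  surjective with connected fibres.

  Finally, let $g$ be an invariant smooth function on $W$. On
  $O\cap\{f\ge0\}$, the function $g\circ\beta$ is the sum of the
  $\tau$--invariant function $g\circ\pi$ and a smooth function that
  vanishes to infinite order along $\{f=0\}$. Both summands define
  smooth functions near $E$. Hence $b$ is a blow-down.
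\end{proof}

\subsection{Replacing the group by a torus}

\begin{proof}[Proof of Lemma~\ref{abelian}]
  Let $\tau$ act by scalar multiplication on $N$ and trivially on
  $\cG^*$. Then $\rho=\frac12\abs{v}^2$, and (i)--(iii) hold. Perform
  the surgery, and apply Lemma~\ref{coupling}(ii) to $Q\to\wt W$.
  Since $Q$ is trivialised outside $E$, the result is a modification
  $W'$ of $W$ along $C/G$, with group $A\times(\T\times\S^1)$ and zero
  level $Z'=Q|_{\wt Z}$.

  Each $x'\in Z'$ is either a pair $(y,t)\in W_+\times\S^1$, or a pair
  $(y,0)\in Q_0$ with $y\in\Sigma$. In both cases $y\in Z-C$, and the
  stabiliser of $x'$ has Lie algebra $\g_y$. This is clear in the
  first case and follows from \eqref{transverse} in the second. So
  \eqref{star} persists, and the orbit of $x'$ has dimension
  $\dim\g y+1$.

  We claim that $m(x')=m(y)$, and that $x'$ is $A$--singular if and
  only if $y$ is. In the first case this holds because $Z'$ is locally
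  $Z\times\S^1$. In the second case the scalings identify,
  $G$--equivariantly, a neighbourhood of $\Sigma$ in $Z$ with a
  neighbourhood of $\Sigma\times\{0\}$ in $\Sigma\times\R$. In the
  same way they identify $Z'\cap Q_0$ with a neighbourhood of
  $\Sigma\times\{0\}$ in $\Sigma\times\C$. Hence the $A$--orbit type
  is constant near $x'$ exactly when it is constant near $y$, and the
  stratum of $x'$ has one dimension more than that of $y$. This proves
  the claim.

  Since $y\notin C$, the values of $m$ on the $A$--singular points of
  $Z'$ are among the finitely many values it took on those of $Z$, and
  $m_0$ no longer occurs. After finitely many repetitions no
  $A$--singular point is left.

  By (M1), a step neither creates nor removes $A$--singular points
  away from its minimal stratum. The images in $M$ of the successive
  minimal strata therefore have union $X_A$, and the composite is a
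  modification along $X_A$.
\end{proof}

\subsection{Removing the isotropy of a circle factor}

The circle actions in the next proof are those of \cite{NP1,NP2}. The
induction is arranged differently, because the orders of the
stabilisers may have no maximum.

\begin{proof}[Proof of Lemma~\ref{circle}]
  On the minimal stratum we have $A_x=\Z_k$, with $k$ locally
  constant. Since $N\ne0$ and $N^{\Z_k}=0$, we have $k\ge2$ and
  \begin{equation*}
    N=N_1\oplus\dotsb\oplus N_{k-1}\;,
  \end{equation*}
  where $\zeta\in\Z_k$ acts on $N_a$ as multiplication by $\zeta^a$.
  This splitting is symmetric and parallel. For $t\in\S^1$, let
  $\phi_t$ act on $N_a$ by $t^a$ and trivially on $\cG^*$, and let
  $\alpha_t$ denote the action of $t\in A$ on $Y$. These two actions
  commute and agree on $\Z_k$, so
  \begin{equation*}
    \tau_{t^k}=\phi_t\circ\alpha_t^{-1}
  \end{equation*}
  defines a circle action, which satisfies (i). It is free, because it
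  covers the inverse of the free action of $A/\Z_k$ on $C$. On $Z_Y$
  the form $\lambda$ vanishes on the generator of $\alpha$, so that
  $\rho=\frac1{2k}\sum_a a\abs{v_a}^2$ there. Thus (ii) and (iii)
  hold, and we may perform the surgery.

  Let $y=(x,\eta,v)\in\Sigma$, with image $[y]\in E\cap\wt Z$, and put
  $I=\{a\mid v_a\ne0\}$. By \eqref{transverse}, $G$ acts locally
  freely at $[y]$. An element $t\in A$ fixes $[y]$ if and only if
  $\phi_ty=\tau_sy$ for some $s$. Projecting to $C$ forces $s=1$.
  Therefore
  \begin{equation}\label{order}
    A_{[y]}=\Z_{k'}\;,\qquad k'=\gcd I<k\;.
  \end{equation}
  The points of $\Sigma$ near $y$ with the same set $I$ form a
  manifold of dimension at least $\dim_xC+1$. Its quotient by $\tau$
  lies in the stratum of $[y]$. As all orbits have dimension $\dim G$,
  we get $m([y])\ge m_0$. On the other hand $\wt Z-E$ is an open
  subset of $Z-C$, so its $A$--singular points have $m>m_0$.

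  Hence the $A$--singular points of $\wt Z$ with $m=m_0$, if there are
  any, form the new minimal stratum. They lie in $E$, and their
  stabilisers have dropped in order as in \eqref{order}. We repeat the
  surgery for as long as such points exist.

  To see that this process has a limit, split the original $C$ into
  the preimages $C_j$ of the components of $C/(G\times K)$, and let
  $k_j$ be the value of $k$ on $C_j$. The $C_j$ have invariant open
  neighbourhoods in $W$ that are pairwise disjoint and form a locally
  finite family. Confine all surgeries to these neighbourhoods and
  their successive transforms. By \eqref{order}, the neighbourhood of
  $C_j$ is altered fewer than $k_j$ times. So the process is locally
  finite, and it is finite if $C$ is compact. Its limit is a
  modification along $C/G$ in which $G$ acts locally freely on the
  zero level, and in which $m>m_0$ at all $A$--singular points.

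  Since $m\le\dim W$, finitely many such modifications remove all
  $A$--singular points. As in the preceding proof, their composite is
  a modification along $X_A$.
\end{proof}

This completes the proofs of Proposition~\ref{almost} and
Theorem~\ref{compact}.

\section{Resolution of non-compact singular sets}

To make the form of Proposition~\ref{almost} closed we use the
relative $h$--principle for open manifolds. The statement below is the
case $B=V-\operatorname{int}L$ of \cite[Theorem~7.2.4]{EM}.

\begin{gromov}
  Let $V$ be a connected manifold, and let $L\subset V$ be a connected
  non-compact submanifold with boundary, of codimension zero and
  closed as a subset. Let $\mathcal{R}$ be an open
  $\operatorname{Diff}(V)$--invariant differential relation for
  sections of a natural fibre bundle over $V$. If a formal solution of
  $\mathcal{R}$ is holonomic near $V-\operatorname{int}L$, then there
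  is a genuine solution on $V$ that agrees with it near
  $V-\operatorname{int}L$.
\end{gromov}

A closed form given near $V-\operatorname{int}L$ need not have any
closed extension. The next lemma rules out this obstruction in our
case. It is related to Sjamaar's de Rham theorem \cite{Sj}, and we
include a direct argument.

\begin{lemma}\label{class}
  For a symplectic quotient $M$, the de Rham class of $\omega_M$ on
  $M-X$ is the restriction of a \v{C}ech class in $H^2(M;\R)$.
\end{lemma}

\begin{proof}
  Apply Proposition~\ref{neighbourhood} to the orbits in $Z$, for
  which $\omega_C=0$. This covers $Z$ by invariant open sets on which
  $\omega=d\lambda_j$, with $\lambda_j$ invariant and
  $\lambda_j(\xi_W)=\mu^\xi$. The differences $\lambda_i-\lambda_j$
  are closed and invariant, and vanish on the orbits. On a tubular
  neighbourhood of an orbit they therefore have an invariant
  primitive, unique up to a constant. These primitives define a
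  \v{C}ech $1$--cocycle on $M$ with values in the sheaf of continuous
  functions modulo locally constant ones. The connecting homomorphism
  sends it to a class in $H^2(M;\R)$. Over $M-X$ the $\lambda_j$
  descend to primitives of $\omega_M$, and there the construction is
  the usual passage from a closed $2$--form to its \v{C}ech class.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
  We take $K$ trivial and $U$ open. By the proof of
  Proposition~\ref{strata}, the pair $(M,X)$ is locally a pair of
  cones, so both spaces are locally connected. As $M$ is metrisable,
  the components $X_j$ of $X$ have open neighbourhoods $U_j\subset U$
  that are pairwise disjoint and form a locally finite family. Each
  $U_j$ is the reduction of an invariant open subset of $W$. It
  suffices to resolve each $U_j$ with support on a neighbourhood of
  $X_j$ whose closure in $M$ lies in $U_j$, and to glue the results to
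  $M-X$. So we may assume that $X$ is connected and, by
  Proposition~\ref{almost}, that it is not compact.

  Choose a closed connected neighbourhood $S\subset U$ of $X$. Let
  $p:\,(\wt M,\wt\omega)\to M$ be the almost symplectic resolution of
  Proposition~\ref{almost}, supported on the interior of $S$. Since
  $p$ is a blow-down, $p^{-1}(S)$ is closed, connected and
  non-compact. Take a smooth function $\wt M\to[0,1]$ equal to $0$ on
  $p^{-1}(S)$ and to $1$ outside $p^{-1}(U)$, and a regular value in
  $(0,1)$. Let $L$ be the component of the corresponding sublevel set
  that contains $p^{-1}(S)$, and let $V$ be the component of $\wt M$
  that contains $L$. Then $L$ is as in Gromov's theorem, and
  \begin{equation*}
    p^{-1}(S)\subset\operatorname{int}L\subset L\subset p^{-1}(U)\;.
  \end{equation*}

  Let $\omega_0$ be a closed $2$--form on $V$ that represents the
  pull-back of the class in Lemma~\ref{class}. Outside $p^{-1}(S)$ we
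  have $\wt\omega=p^*\omega_M$, so $\wt\omega-\omega_0$ is exact
  there. By cutting off a primitive and adding its differential to
  $\omega_0$, we achieve $\omega_0=\wt\omega$ near
  $V-\operatorname{int}L$.

  Consider pairs $(\psi,\gamma)$ consisting of a map $\psi:\,V\to V$
  and a $1$--form $\gamma$ on $V$. They are the sections of a natural
  bundle, on which diffeomorphisms act by pull-back. The condition
  \begin{equation*}
    \psi^*\omega_0+d\gamma\quad\text{is non-degenerate}
  \end{equation*}
  is an open $\operatorname{Diff}(V)$--invariant relation of first
  order. A formal solution is given by the $1$--jet of the identity
  map, together with the formal $1$--jet of $\gamma$ whose value is
  zero and whose derivative is skew-symmetric, with formal exterior
  derivative $\wt\omega-\omega_0$. Near $V-\operatorname{int}L$ this
  is the $1$--jet of $(\mathrm{id},0)$.

  Gromov's theorem yields a solution $(\psi,\gamma)$ equal to
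  $(\mathrm{id},0)$ near $V-\operatorname{int}L$. The form
  $\psi^*\omega_0+d\gamma$ is symplectic on $V$ and equals
  $p^*\omega_M$ outside $L$. On the other components of $\wt M$ we
  keep $\wt\omega=p^*\omega_M$. With this form, $p$ is a symplectic
  resolution supported on $U$.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{neighbourhood}}

Let $B=\ker\vartheta\subset TC$, and use a symmetric metric to realise
$N$ as a complement of $\cG$ in $TC^\omega$. The subbundles $B$ and
$N$ of $TW|_C$ are symplectic and $\omega$--orthogonal, and $\cG$ is a
Lagrangian subbundle of $(B\oplus N)^\omega$. A symmetric compatible
complex structure on the latter bundle maps $\cG$ to a Lagrangian
complement, which $\omega$ identifies with $\cG^*$. This gives a
symmetric isomorphism
\begin{equation*}
  TY|_C=B\oplus\cG\oplus\cG^*\oplus N\longrightarrow TW|_C\;.
\end{equation*}
It takes $\omega_Y$ to $\omega$, since along $C$ the form $\omega_Y$
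is the sum of $\omega|_B$, the natural pairing on $\cG^*\oplus\cG$,
and $\omega_N$. Using the exponential map of a symmetric metric, we
may therefore regard $(\omega,\mu)$ as defined near $C$ in $Y$, with
$\omega=\omega_Y$ and $\mu=\mu_Y=0$ at all points of $C$.

Let $e_t$ be fibrewise multiplication by $t$ on $Y$, and let
$\mathcal{E}$ be the Euler vector field. The homotopy operator
\begin{equation*}
  \mathcal{I}\kappa=\int_0^1e_t^*(i_{\mathcal{E}}\kappa)\,\frac{dt}{t}
\end{equation*}
satisfies $d\mathcal{I}+\mathcal{I}d=\mathrm{id}-e_0^*$. It preserves
symmetric forms near $C$ and anticommutes with $i_{\xi_Y}$. Put
$\gamma=\mathcal{I}(\omega-\omega_Y)$. This form vanishes to second
order along $C$, and
\begin{equation}\label{moment}
  \gamma(\xi_Y)=-\mathcal{I}\,i_{\xi_Y}(\omega-\omega_Y)
  =\mathcal{I}\,d(\mu^\xi-\mu_Y^\xi)=\mu^\xi-\mu_Y^\xi\;.
\end{equation}

For $s\in[0,1]$ let $\omega_s=\omega_Y+s(\omega-\omega_Y)$ and
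$\mu_s=\mu_Y+s(\mu-\mu_Y)$. Near $C$ the forms $\omega_s$ are
non-degenerate, with moment maps $\mu_s$. Define symmetric vector
fields $R_s$ by $i_{R_s}\omega_s=-\gamma$. They vanish to second order
along $C$. So their flow $\Psi_s$ exists near $C$ up to time one, and
is the identity to first order along $C$. By \eqref{moment},
\begin{equation*}
  d\mu_s^\xi(R_s)=\omega_s(R_s,\xi_Y)=-\gamma(\xi_Y)
  =-\frac{d}{ds}\mu_s^\xi\;,
\end{equation*}
and hence $\Psi_1^*\mu=\mu_Y$. This computation does not use
closedness.

If $\omega$ is closed, then so is $\omega_Y$, and
$d\gamma=\omega-\omega_Y$. In that case
$\frac{d}{ds}\Psi_s^*\omega_s=\Psi_s^*(-d\gamma+\omega-\omega_Y)=0$,
so $\Psi_1^*\omega=\omega_Y$.

In general, identify the two neighbourhoods by $\Psi_1$. The symmetric
form $\omega_Y-\omega$ then vanishes at points of $C$. It is
annihilated by every $\xi_Y$, because the moment maps agree. Let
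$\chi$ be a symmetric function with values in $[0,1]$, equal to $1$
near $C$, and supported in a neighbourhood of $C$ on which all convex
combinations of $\omega$ and $\omega_Y$ are non-degenerate. Then
$\omega+\chi\,(\omega_Y-\omega)$ is non-degenerate, has moment map
$\mu$, and equals $\omega_Y$ near $C$.

Finally, all maps used commute with $\sigma_i$ near $C\cap D_i$, so
there they match $D_i$ with the fixed set of the linear involution.
Both of these closed sets miss a neighbourhood of $C-D_i$. As the
marking is locally finite, the sets and the germs of the involutions
correspond for all $i$ once the neighbourhood of $C$ is small
enough.\qed

\end{document}
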